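\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newenvironment{Proof}{\noindent{\sc Proof.}}{\qed}
\def\RR{{\mathbb R}}
\def\SS{{\mathbb S}}
\def\K{{\mathcal K}}
\def\C{{\mathcal C}}
\def\e{\varepsilon}
\def\ip#1#2{\langle #1,#2\rangle}

\begin{document}

\title{Optimal sparsification of Minkowski sums in fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n\ge2$, and let $K$ be a Minkowski average of any number of compact convex subsets of the unit ball of $\RR^n$. We prove that some weighted average of only $N$ of these sets lies within Hausdorff distance $c\sqrt n\,N^{-(n+2)/(2n-2)}$ of $K$, where $c$ is an absolute constant. The exponent is optimal in every dimension, the factor $\sqrt n$ cannot be reduced uniformly in $N$, and the weights may be taken equal if $n\ge5$. This rate was known when the summands are segments. As consequences, we show that the number of terms needed to approximate an arbitrary sum of $p$-th powers of norms on $\RR^n$ with relative error $\e$ has the exact order $\e^{-2(n-1)/(n+2)}$ for every $p\ge1$, and we obtain the optimal rate in Hadwiger's theorem on rotation means.
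\end{abstract}

\section{Introduction}

A zonotope is a finite Minkowski sum of segments, and a zonoid is a limit of zonotopes. The following theorem is the outcome of a line of work that began with a question of Betke and McMullen \cite{bm}. If $Z\subset\RR^n$ is a zonoid centered at the origin and $0<\e<1$, then there is a sum $P$ of $N$ segments such that
\begin{equation}\label{zonoid}
(1-\e)Z\subseteq P\subseteq(1+\e)Z,\qquad N\le c(n)\,\e^{-2(n-1)/(n+2)}.
\end{equation}
Bourgain, Lindenstrauss and Milman \cite{blm89} showed that the exponent cannot be improved when $Z$ is the Euclidean ball. Bourgain and Lindenstrauss \cite{bl88,bl93} attained it for the ball up to a logarithmic factor. Matou\v sek \cite{mat} proved (\ref{zonoid}) for all zonoids when $n\ge5$, and with an additional logarithm when $n=3,4$. This logarithm was removed by Siegel \cite{siegel}.

The same question can be asked for arbitrary summands. Given compact convex sets $K_1,\dots,K_m\subset\RR^n$, how well can one achieve
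\begin{equation}\label{general}
K_1+\dots+K_m\approx w_1K_1+\dots+w_mK_m
\end{equation}
with weights $w_i\ge0$, at most $N$ of which are nonzero? We mention three settings in which this question arises.

The first is the sparsification of sums of norms, which is the case of symmetric $K_i$. Jambulapati, Lee, Liu and Sidford \cite{jlls} proved that any sum of norms on $\RR^n$ can be approximated with relative error $\e$ by a weighted sum of $n\e^{-2}$ of them, up to logarithmic factors. For segments, Reis and Rothvoss \cite{rr} recently obtained a bound linear in $n$. These results are designed for large $n$, and do not improve on $\e^{-2}$ when $n$ is fixed. Better exponents are known for sums of the special form $\sum_i|\ip{u_i}{x}|^p$. Here the exponent is $2(n-1)/(n+2p)$, up to logarithmic factors, when $p$ is not an even integer; see Li, Lin and Woodruff \cite{llw} and Li \cite{li}.

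The second is Hadwiger's theorem \cite{hadwiger} that weighted Minkowski averages of rotated copies of any convex body come arbitrarily close to a ball. Bourgain, Lindenstrauss and Milman \cite{blm88} made this quantitative using random rotations, for which the error is no better than $N^{-1/2}$ in general.

The third is the replacement of an average of many convex loss functions of a few parameters by an average of a small number of them.

In this paper, we determine the optimal order of approximation in (\ref{general}) in every dimension. It turns out that arbitrary convex summands are no worse than segments, and that there is no logarithmic loss. Moreover, our upper and lower bounds differ only by a fixed power of $n$, uniformly in $N$. To our knowledge, a polynomial dependence on $n$ together with the optimal exponent is new even in (\ref{zonoid}).

The outer scheme of the proof is that of \cite{mat,siegel}: one repeatedly discards a fixed fraction of the summands by a partial coloring, imposing exact linear conditions at a coarse scale and inequalities at the finer scales. The geometric estimates in those papers depend on the fact that the support function of a segment is linear on each side of a hyperplane. General support functions have no such structure. We use instead a metric on the sphere which depends on the \emph{average} of the bodies. It comes from the construction of approximating polytopes by Dudley \cite{dudley} and by Bronshtein and Ivanov \cite{bi}. Our main observation is that this one metric controls, in mean square, the errors of linearization of all the individual summands, with the exponent $3/2$ that the problem requires.

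Section~\ref{bodysect} collects the facts on convex bodies that we use, and Section~\ref{meansect} introduces the quantities to be estimated. The theorems are stated in Section~\ref{mainsect}. Section~\ref{prepsect} contains the lemmas on which they rest, and the proofs are completed in Section~\ref{proofsect}.

\section{Convex bodies}\label{bodysect}

The material in this section is standard, and can be found in \cite{ball,schneider}. Throughout, $n\ge2$ and $d=n-1$. The Euclidean norm in any dimension is denoted by $|\cdot|$. The closed unit ball of $\RR^n$ is $B$, its boundary is $\SS$, and $\sigma$ is the rotation invariant probability measure on $\SS$. We write $\|f\|_\infty=\sup_{x\in\SS}|f(x)|$.

By a \emph{body} we mean a nonempty compact convex subset of $\RR^n$; it need not have interior points. The \emph{support function} of a body $K$ is $h_K(x)=\max_{\xi\in K}\ip{\xi}{x}$. The support functions are precisely the sublinear (convex and positively homogeneous) functions on $\RR^n$. One has $h_{sK+tL}=sh_K+th_L$ for $s,t\ge0$, and $K\subseteq L$ if and only if $h_K\le h_L$. The \emph{Hausdorff distance} is
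$$
d_H(K,L)=\|h_K-h_L\|_\infty .
$$
The class $\K$ of bodies contained in $B$ is compact in this metric.

Surface area is monotone under inclusion of convex bodies, and for $r>0$, the surface area of $K+rB$ is the derivative of its volume with respect to $r$. John's theorem states that a body with interior points has an affine image lying between $B$ and $nB$. It also states that every norm $F$ on $\RR^n$ satisfies $|x|\le F(x)\le\sqrt n|x|$ after a linear change of variables. Finally, for $u\in\SS$,
\begin{equation}\label{sphere}
\gamma_n:=\int_\SS|\ip ux|\,d\sigma(x)\ge\frac1{\sqrt{2n}},\qquad \sigma\{x:\ip ux\ge1/2\}\le e^{-n/8}.
\end{equation}

\section{Minkowski means}\label{meansect}

It is convenient to treat finite and continuous averages together. If $\mu$ is a Borel probability measure on $\K$, its \emph{Minkowski mean} $M(\mu)$ is the body with support function $\int_\K h_K\,d\mu(K)$.

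\begin{definition}
For an integer $N\ge1$, let
$$
e_N(\mu)=\min d_H\Bigl(M(\mu),\sum_{j=1}^Nw_jK_j\Bigr),
$$
where the minimum is over all $K_1,\dots,K_N$ in the support of $\mu$, not necessarily distinct, and all $w_j\ge0$ with $\sum_jw_j=1$. The same minimum with $w_j=1/N$ for all $j$ is denoted by $e_N^*(\mu)$. We put
$$
E_n(N)=\sup_\mu e_N(\mu),\qquad E_n^*(N)=\sup_\mu e_N^*(\mu).
$$
\end{definition}

\noindent\textsc{Example 1.} Let $\mu_0$ be the distribution of the segment $[-u,u]$, where $u$ has distribution $\sigma$. Then $M(\mu_0)=\gamma_nB$, and the approximating bodies are zonotopes.\qed

\noindent\textsc{Example 2.} More generally, let $K\in\K$, and let $\mu_K$ be the distribution of $UK$, where $U$ is Haar distributed on $SO(n)$. The support of $\mu_K$ consists of the rotated copies of $K$. The mean $M(\mu_K)$ is the ball $r(K)B$, where $r(K)=\int_\SS h_K\,d\sigma$ is half the mean width of $K$.\qed

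\noindent\textbf{Constant convention:}\\
\emph{The symbols $c,c_1,c_2$ denote positive absolute constants, which may change from one occurrence to the next. In particular, they do not depend on the dimension. We write}
$$
\alpha=\alpha_n=\frac12+\frac3{2d}=\frac{n+2}{2(n-1)},\qquad\mbox{so that }\ \frac12<\alpha\le2 .
$$

\section{Main theorems}\label{mainsect}

Our principal result is the following.

\begin{theorem}\label{maintheo}
Let $n\ge2$ and $N\ge1$.\\
{\rm (a)} We have $E_n(N)\le c_1n^{1/2}N^{-\alpha}$.\\
{\rm (b)} We have $E_n(N)\ge e_N(\mu_0)\ge c_2n^{-5/4}N^{-\alpha}$.\\
{\rm (c)} If $N\le n/12$, then $E_n(N)\ge1/4$.
\end{theorem}

Apart from its explicit dependence on $n$, part (b) is the lower bound of \cite{blm89}. Part (c) with $N=\lfloor n/12\rfloor$ shows that $n^{1/2}$ in (a) cannot be replaced by a function of $n$ of smaller order.

Next, we consider equal weights.

\begin{theorem}\label{equaltheo}
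{\rm (a)} If $n\ge5$, then $E_n^*(N)\le c\,n^{1/2}N^{-\alpha}$.\\
{\rm (b)} If $n=2$ or $n=3$, then $1/(2N)\le E_n^*(N)\le c/N$.\\
{\rm (c)} If $n=4$, then $1/(2N)\le E_n^*(N)\le c\log(2N)/N$.
\end{theorem}

Thus, equal weights attain the optimal order for $n\ge5$, and cannot do so in general for $n\le3$. We do not know whether the logarithm in (c) is needed.

Applied to Example 2, these theorems give the sharp form of Hadwiger's theorem.

\begin{theorem}\label{rottheo}
For every $K\in\K$ and $N\ge1$, there exist $U_1,\dots,U_N\in SO(n)$ and $w_j\ge0$ with $\sum_jw_j=1$ such that
$$
d_H\Bigl(\sum_{j=1}^Nw_jU_jK,\ r(K)B\Bigr)\le c\,n^{1/2}N^{-\alpha}.
$$
If $n\ge5$, one may take $w_j=1/N$. The order $N^{-\alpha}$ cannot be improved when $K$ is a diameter of $B$.
\end{theorem}

We leave open whether equal weights suffice here for every $K$ when $n=3,4$.

We now turn to relative errors, for which no normalization of the summands is needed.

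\begin{theorem}\label{normtheo}
Let $1\le p<\infty$ and $N\ge1$.\\
{\rm (a)} For any seminorms $F_1,\dots,F_m$ on $\RR^n$, there exist $w_1,\dots,w_m\ge0$, at most $N$ of them nonzero, such that
\begin{equation}\label{normineq}
\Bigl|\sum_{i=1}^mw_iF_i(x)^p-\sum_{i=1}^mF_i(x)^p\Bigr|\le\e\sum_{i=1}^mF_i(x)^p,\qquad x\in\RR^n,
\end{equation}
with $\e=c\,p\,2^{p/2}n^{p+1/2}N^{-\alpha}$.\\
{\rm (b)} There is a finite family of norms on $\RR^n$ for which {\rm(\ref{normineq})}, with nonnegative weights of which at most $N$ are nonzero, forces $\e\ge c\,n^{-5/4}N^{-\alpha}$.
\end{theorem}

For fixed $n$ and $p$, the number of terms needed in the worst case is therefore of exact order $\e^{-2(n-1)/(n+2)}$. In contrast with the sums $\sum_i|\ip{u_i}x|^p$ studied in \cite{llw,li}, the exponent does not depend on $p$, and the even integers are not exceptional. For $p=1$ and $0<\e<1$, part (a) shows that $c\,n^3\e^{-2(n-1)/(n+2)}$ terms suffice. Taking $F_i(x)=|\ip{u_i}x|$, we obtain (\ref{zonoid}) with $c(n)=cn^3$.

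The last theorem deals with summands which are not symmetric, and with convex functions.

\begin{theorem}\label{convtheo}
Let $N\ge1$.\\
{\rm (a)} Let $K=K_1+\dots+K_m$ be a sum of bodies in $\RR^n$, and let $K$ have interior points. If $\e:=c\,n^2N^{-\alpha}<1$, then there exist $a,b\in\RR^n$ and $w_i\ge0$, at most $N$ of them nonzero, such that
$$
(1-\e)(K-a)\subseteq\sum_{i=1}^mw_iK_i-b\subseteq(1+\e)(K-a).
$$
{\rm (b)} Let $f_1,\dots,f_m$ be convex functions with Lipschitz constant at most $1$ on the unit ball of $\RR^d$, $d\ge1$. There exist $w_i\ge0$ with $\sum_iw_i=1$, at most $N$ of them nonzero, such that
$$
\sup_{|x|\le1}\Bigl|\frac1m\sum_{i=1}^mf_i(x)-\sum_{i=1}^mw_if_i(x)\Bigr|\le c\sqrt d\,N^{-\frac12-\frac3{2d}}.
$$
\end{theorem}

\section{Preparatory results}\label{prepsect}

In Section~\ref{netsect}, we linearize a family of support functions simultaneously. In Section~\ref{roundsect}, we use this linearization to round half of the coefficients of a Minkowski combination. Section~\ref{varsect} contains the estimate needed for the lower bounds.

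\subsection{A metric adapted to the mean}\label{netsect}

Let $K_1,\dots,K_m\in\K$ and $h_i=h_{K_i}$. For each $x\in\SS$, we fix a point $q_i(x)\in K_i$ with $\ip{q_i(x)}x=h_i(x)$. No regularity of this selection is required. For $x,y\in\SS$, let
$$
q(x)=\frac1m\sum_{i=1}^mq_i(x),\qquad \rho(x,y)=\bigl|(x+q(x))-(y+q(y))\bigr| .
$$
Let $R(x,y)\in\RR^m$ be the vector with coordinates
$$
R_i(x,y)=h_i(x)-\ip{q_i(y)}x .
$$
Thus, $R_i(x,y)$ is the error at $x$ of the linearization of $h_i$ at $y$.

\begin{lemma}\label{netlemma}
{\rm (a)} The function $\rho$ is a metric on $\SS$, and
\begin{equation}\label{threehalves}
|R(x,y)|^2\le\frac m2\,\rho(x,y)^3,\qquad x,y\in\SS .
\end{equation}
{\rm (b)} For $0<\delta\le1$, there is a set $\C\subset\SS$ with at most $(20/\delta)^d$ elements such that each $x\in\SS$ satisfies $\rho(x,y)\le\delta$ for some $y\in\C$.
\end{lemma}

\begin{Proof}
Since $q_i(y)\in K_i$, we have $R_i(x,y)\ge0$. Moreover,
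$$
R_i(x,y)+R_i(y,x)=\ip{q_i(x)-q_i(y)}{x-y}.
$$
Consequently,
\begin{equation}\label{bregman}
0\le R_i(x,y)\le\ip{q_i(x)-q_i(y)}{x-y}\le2|x-y| .
\end{equation}
Let $a=x-y$ and $b=q(x)-q(y)$. Averaging (\ref{bregman}) over $i$ shows that $\ip ab\ge0$. Hence $\rho(x,y)=|a+b|\ge|a|$, and it follows that $\rho$ is a metric. Since also $4\ip ab\le|a+b|^2$, we obtain from (\ref{bregman}) that
$$
\max_iR_i(x,y)\le2\rho(x,y),\qquad \sum_{i=1}^mR_i(x,y)\le m\ip ab\le\frac m4\rho(x,y)^2 .
$$
The product of these two estimates gives (\ref{threehalves}).

Part (b) is the packing argument of \cite{dudley,bi}; we keep track of the constant. Let $K=m^{-1}\sum_iK_i\subseteq B$. The point $q(x)$ maximizes $\ip{\cdot}x$ on $K$, so $x+q(x)$ is at distance exactly $1$ from $K$. Suppose that $k$ points of $\SS$ have mutual $\rho$-distances greater than $\delta$. The balls of radius $\delta/2$ about the corresponding points $x+q(x)$ are disjoint, and lie in the shell
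$$
\{\xi\in\RR^n:\ 1-\delta/2\le\mathrm{dist}(\xi,K)\le1+\delta/2\}.
$$
We have $K+rB\subseteq(5/2)B$ for $r\le3/2$. By the monotonicity of surface area, the shell has volume at most $\delta n(5/2)^d\,\mathrm{vol}(B)$. Therefore,
$$
k\le\delta n(5/2)^d(2/\delta)^n=2n(5/\delta)^d\le(20/\delta)^d,
$$
because $2n\le4^d$. A maximal set of such points has the required property.
\end{Proof}

\subsection{Partial rounding}\label{roundsect}

We recall the partial coloring theorem of Lovett and Meka \cite{lm}. Their statement concerns the cube $[-1,1]^m$, and produces coordinates arbitrarily close to the endpoints. The form below follows by rescaling and compactness.

\begin{prop}\label{lmprop}
Let $u\in[0,1]^m$, let $a_1,\dots,a_k\in\RR^m$, and let $\lambda_1,\dots,\lambda_k\ge0$ satisfy
\begin{equation}\label{entropy}
\sum_{l=1}^k\exp(-\lambda_l^2/16)\le m/16 .
\end{equation}
Then there exists $v\in[0,1]^m$, with at least $m/2$ coordinates in $\{0,1\}$, such that $|\ip{v-u}{a_l}|\le\lambda_l|a_l|$ for $l=1,\dots,k$.
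\end{prop}

We call $\lambda_l$ the threshold of $a_l$. The next lemma is the main step of the paper.

\begin{lemma}\label{roundlemma}
Let $m\ge2$, $K_1,\dots,K_m\in\K$, and $u\in[0,1]^m$. There exists $v\in[0,1]^m$, with at least $m/2$ coordinates in $\{0,1\}$, such that $\sum_iv_i=\sum_iu_i$ and
\begin{equation}\label{roundest}
\Bigl\|\sum_{i=1}^m(v_i-u_i)h_{K_i}\Bigr\|_\infty\le c\sqrt n\,m^{1-\alpha}.
\end{equation}
\end{lemma}

\begin{Proof}
Suppose first that $m<32$. By transferring mass between pairs of coordinates, we can keep the sum fixed and move all but at most one coordinate into $\{0,1\}$. The left side of (\ref{roundest}) is then at most $32$, while $m^{1-\alpha}\ge1/32$. We therefore assume that $m\ge32$, and use the notation of Section~\ref{netsect}.

Let
$$
\delta_0=\min(1,\ 2560\,m^{-1/d}),\qquad \delta_j=2^{-j}\delta_0,
$$
and fix an integer $J\ge1$ with $m\delta_J^{3/2}\le m^{1-\alpha}$. For $0\le j\le J$, let $\C_j$ be the set given by Lemma~\ref{netlemma}(b) with $\delta=\delta_j$. For $j\ge1$ and $y\in\C_j$, choose $\pi_j(y)\in\C_{j-1}$ with $\rho(y,\pi_j(y))\le\delta_{j-1}$. We define linear subspaces of $\RR^m$ by
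\begin{align*}
W_{0,y}&=\bigl\{(\ip{q_i(y)}\xi)_{i=1}^m:\ \xi\in\RR^n\bigr\},&&y\in\C_0,\\
W_{j,y}&=\bigl\{(\ip{q_i(y)-q_i(\pi_j(y))}\xi)_{i=1}^m:\ \xi\in\RR^n\bigr\},&&y\in\C_j,\ 1\le j\le J .
\end{align*}
Each has dimension at most $n$. By the usual volume argument, the unit sphere of $W_{j,y}$ has a $1/2$-net $T_{j,y}$ with at most $5^n\le25^d$ elements. (It is empty if $W_{j,y}=\{0\}$.)

We apply Proposition~\ref{lmprop} to the following vectors:
\begin{itemize}
\item[(i)] the elements of $T_{j,y}$, for $0\le j\le J$ and $y\in\C_j$, with threshold $\theta_j=16\sqrt{(j+1)d}$;
\item[(ii)] the vector $(1,\dots,1)$, with threshold $0$;
\item[(iii)] in the case $\delta_0<1$ only, a basis of each $W_{0,y}$, $y\in\C_0$, with threshold $0$.
\end{itemize}
We verify (\ref{entropy}). Since $\delta_0^{-d}\le m$, the contribution of (i) is at most
$$
\sum_{j\ge0}25^d(20/\delta_j)^de^{-16(j+1)d}\le m\sum_{j\ge0}\bigl(500\cdot2^je^{-16(j+1)}\bigr)^d\le m/32 .
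$$
If $\delta_0=1$, the remaining contribution is $1\le m/32$. If $\delta_0<1$, it is at most
$$
1+n(20/\delta_0)^d\le(80/\delta_0)^d=m/32^d\le m/32 .
$$
Thus, (\ref{entropy}) holds. Let $v$ be the resulting vector, and let $z=v-u$. By (ii), $\sum_iz_i=0$. By (i), the orthogonal projection of $z$ onto $W_{j,y}$ has norm at most $2\theta_j$, so that
\begin{equation}\label{subspace}
|\ip zb|\le2\theta_j|b|,\qquad b\in W_{j,y}.
\end{equation}

Now let $x\in\SS$. Choose $x_J\in\C_J$ with $\rho(x,x_J)\le\delta_J$, and put $x_{j-1}=\pi_j(x_j)$ for $j=J,\dots,1$. Then
$$
\rho(x,x_j)\le\delta_J+\dots+\delta_j\le2\delta_j,\qquad 0\le j\le J .
$$
We have the telescoping decomposition
\begin{equation}\label{telescope}
(h_i(x))_{i=1}^m=b_0+\sum_{j=1}^Jb_j+R(x,x_J),
\end{equation}
where
$$
b_0=(\ip{q_i(x_0)}x)_{i=1}^m\in W_{0,x_0},\qquad b_j=(\ip{q_i(x_j)-q_i(x_{j-1})}x)_{i=1}^m\in W_{j,x_j}.
$$
For $j\ge1$, we have $b_j=R(x,x_{j-1})-R(x,x_j)$, and (\ref{threehalves}) yields
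$$
|b_j|\le\sqrt{m/2}\,\bigl((4\delta_j)^{3/2}+(2\delta_j)^{3/2}\bigr)\le8\sqrt m\,\delta_j^{3/2}.
$$
Together with (\ref{subspace}), this gives
\begin{equation}\label{level}
|\ip z{b_j}|\le16\,\theta_j\sqrt m\,\delta_j^{3/2}.
\end{equation}
The estimate (\ref{level}) is valid also for $j=0$. Indeed, if $\delta_0<1$, then $\ip z{b_0}=0$ by (iii); and if $\delta_0=1$, it follows from (\ref{subspace}) and $|b_0|\le\sqrt m$. Finally, $|z|\le\sqrt m$, so that (\ref{threehalves}) and the choice of $J$ give $|\ip z{R(x,x_J)}|\le m^{1-\alpha}$. Taking the inner product of (\ref{telescope}) with $z$, we conclude that
$$
\Bigl|\sum_{i=1}^mz_ih_i(x)\Bigr|\le256\sqrt{md}\;\delta_0^{3/2}\sum_{j\ge0}\sqrt{j+1}\,2^{-3j/2}+m^{1-\alpha}.
$$
Since $\sqrt m\,\delta_0^{3/2}\le c\,m^{1/2-3/(2d)}=c\,m^{1-\alpha}$, this proves (\ref{roundest}).
\end{Proof}

\subsection{Sums of segments}\label{varsect}

The following lemma is a version of the lower bound in \cite{blm89} with an explicit constant. It is obtained by summing the inequalities of Welch \cite{welch} against the Taylor coefficients of a kernel.

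\begin{lemma}\label{varlemma}
Let $u_1,\dots,u_N\in\SS$, $w_j\ge0$, $W=\sum_jw_j$, and $f(x)=\sum_jw_j|\ip{u_j}x|$. Then
$$
\|f-r\|_\infty\ge c\,Wn^{-5/4}N^{-\alpha}\qquad\mbox{for every }r\in\RR .
$$
\end{lemma}

\begin{Proof}
It suffices to estimate from below the variance $V$ of $f$ with respect to $\sigma$, since $V\le\|f-r\|_\infty^2$. Let $u,v\in\SS$ and $t=\ip uv$. The classical formula for the expected absolute value of the product of two correlated Gaussian variables gives
$$
\int_\SS|\ip ux||\ip vx|\,d\sigma(x)=\frac2{\pi n}\bigl(\sqrt{1-t^2}+t\arcsin t\bigr)=\frac2{\pi n}\Bigl(1+\sum_{k\ge1}\beta_kt^{2k}\Bigr),
$$
where
$$
\beta_k=\binom{2k-2}{k-1}\frac{4^{1-k}}{2k(2k-1)}\ge ck^{-5/2}.
$$
The series converges uniformly on $[-1,1]$. Let $s_k=\int_\SS\ip uv^{2k}d\sigma(v)$. Integrating the preceding identity in $v$ gives $\gamma_n^2=\frac2{\pi n}(1+\sum_k\beta_ks_k)$. Since $\int f\,d\sigma=W\gamma_n$, we obtain
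$$
V=\frac2{\pi n}\sum_{k\ge1}\beta_kD_k,\qquad D_k=\sum_{i,j}w_iw_j\ip{u_i}{u_j}^{2k}-W^2s_k .
$$
Each $D_k$ is nonnegative, being the squared norm of the tensor
$$
\sum_jw_ju_j^{\otimes2k}-W\int_\SS u^{\otimes2k}d\sigma(u).
$$
Keeping only the terms with $i=j$, we also have $D_k\ge W^2(1/N-s_k)$. Now,
$$
s_k=\prod_{l=0}^{k-1}\frac{2l+1}{2l+n}\le\exp\Bigl(-d\sum_{l=0}^{k-1}\frac1{2l+n}\Bigr)\le(1+2k/n)^{-d/2}.
$$
Hence $D_k\ge W^2/(2N)$ for $k\ge k_0:=\lceil n(2N)^{2/d}\rceil$. Since $k_0\le8nN^{2/d}$,
$$
V\ge\frac{cW^2}{nN}\,k_0^{-3/2}\ge c\,W^2n^{-5/2}N^{-1-3/d}=c\,W^2n^{-5/2}N^{-2\alpha}.
$$
\end{Proof}

\section{Proofs of the results in Section~\ref{mainsect}}\label{proofsect}

\noindent\textsc{Proof of Theorem~\ref{maintheo}.}
Since $E_n(N)\le2$, we may assume in part (a) that $N\ge3$. The support of $\mu$ is compact. We split it into finitely many Borel sets of diameter at most $N^{-\alpha}$, and move the mass of each set to one of its elements. This changes the mean by at most $N^{-\alpha}$. It is therefore enough to approximate a finite convex combination $\sum_{i=1}^mw_iK_i$ with all $w_i>0$.

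Suppose that $m>N$, and let $I=\{i:w_i\le2/m\}$. Then $|I|\ge m/2\ge2$. We apply Lemma~\ref{roundlemma} to the bodies $K_i$, $i\in I$, with $u_i=mw_i/8\le1/4$. Since $\sum_{i\in I}v_i\le|I|/4$, at most $|I|/4$ of the $v_i$ are equal to $1$. Hence at least $|I|/4\ge m/8$ of them are equal to $0$. Define $w_i'=8v_i/m$ for $i\in I$, and $w_i'=w_i$ otherwise. The new weights are nonnegative and have sum $1$, and at most $7m/8$ of them are nonzero. Since $m/2\le|I|\le m$ and $|1-\alpha|\le1$,
$$
d_H\Bigl(\sum_iw_iK_i,\sum_iw_i'K_i\Bigr)\le\frac8m\,c\sqrt n\,|I|^{1-\alpha}\le c\sqrt n\,m^{-\alpha}.
$$
We discard the terms of weight zero, and repeat this step as long as more than $N$ terms remain. The successive values of $m$ exceed $N$, and each is at most $7/8$ of the preceding one. The total error is thus at most
$$
c\sqrt n\,N^{-\alpha}\sum_{k\ge0}(7/8)^{k/2}.
$$
This proves (a).

Part (b) is Lemma~\ref{varlemma} with $W=1$ and $r=\gamma_n$.

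To prove (c), let $m=2N\le n/6$. By (\ref{sphere}), a maximal subset of $\SS$ with mutual inner products at most $1/2$ has at least $e^{n/8}\ge2^m$ elements. We label $2^m$ of these as $x_A$, $A\subseteq\{1,\dots,m\}$. Let $K_i$ be the convex hull of $(1/2)B$ and the points $x_A$ with $i\in A$. Then $h_{K_i}(x_A)$ equals $1$ if $i\in A$, and $1/2$ otherwise. Let $\mu$ be uniform on $K_1,\dots,K_m$. Given a convex combination of at most $N$ of these bodies, let $A$ be the set of unused indices. At $x_A$, the support function of the combination equals $1/2$, whereas that of $M(\mu)$ equals $1/2+|A|/(2m)\ge3/4$.
\qed

\noindent\textsc{Proof of Theorem~\ref{equaltheo}.}
Let $\sum_{j=1}^Nw_jK_j$ be the approximation given by Theorem~\ref{maintheo}(a). Write $Nw_j=k_j+u_j$, where $k_j\ge0$ is an integer and $0\le u_j<1$. We apply Lemma~\ref{roundlemma} repeatedly, each time to those coordinates of $u$ which are not yet in $\{0,1\}$. Their number is never exactly one, because $\sum_ju_j$ is an integer and is preserved. The process therefore ends with nonnegative integers $k_j'$ whose sum is $N$.

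If $m_0,m_1,\dots$ are the numbers of coordinates involved in the successive steps, then $m_0\le N$ and $m_{l+1}\le m_l/2$. Using $k_j'$ copies of $K_j$, we obtain
$$
e_N^*(\mu)\le c\sqrt n\,N^{-\alpha}+\frac{c\sqrt n}N\sum_lm_l^{1-\alpha}.
$$
If $n\ge5$, then $1-\alpha\ge1/8$, and the last sum is at most $cN^{1-\alpha}$. If $n=4$, then $\alpha=1$, and the sum is at most $c\log(2N)$. If $n\le3$, then $1-\alpha\le-1/4$, and the sum is at most $c$. This proves the upper bounds.

For the lower bounds, let $\mu$ give mass $1/(2N)$ to $B$, and the remaining mass to $\{0\}$. Then $M(\mu)$ is a ball of radius $1/(2N)$, while every competitor is a concentric ball whose radius is a multiple of $1/N$.
\qed

\noindent\textsc{Proof of Theorem~\ref{rottheo}.}
The upper bounds are Theorems~\ref{maintheo}(a) and \ref{equaltheo}(a) for the measure $\mu_K$. If $K$ is a diameter of $B$, then $\mu_K=\mu_0$, and Theorem~\ref{maintheo}(b) applies.
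\qed

For $p>1$, the function $F^p$ is not a support function. In the next proof, we use the fact that it becomes one on $\SS$ after the addition of a constant.

\medskip
\noindent\textsc{Proof of Theorem~\ref{normtheo}.}
We discard the seminorms which vanish identically, and let $F=(\sum_iF_i^p)^{1/p}$. We may assume that $F$ is a norm, by passing to the quotient by its null space. Indeed, the asserted value of $\e$ increases with the dimension, and in dimension at most one, a single term gives equality. By John's theorem, we may further assume that $1\le F\le\sqrt n$ on $\SS$.

Let $r_i=\|F_i\|_\infty$ and $Q=\sum_ir_i^p$. The seminorm $F_i$ is the support function of a symmetric body containing a vector $a_i$ of length $r_i$, so $F_i(x)\ge|\ip{a_i}x|$. By Jensen's inequality, $\int F_i^p\,d\sigma\ge(\gamma_nr_i)^p$. Summing over $i$ and using (\ref{sphere}), we get
\begin{equation}\label{totalmass}
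Q\le\gamma_n^{-p}\int_\SS F^p\,d\sigma\le2^{p/2}n^p .
\end{equation}
For $0\le s\le1$, the convexity of $s^p$ gives
$$
\frac{s^p+p-1}p=\sup_{0<\tau\le1}\bigl(\tau^{p-1}s+(1-1/p)(1-\tau^p)\bigr).
$$
Therefore, the sublinear function
$$
g_i(x)=\sup_{0<\tau\le1}\bigl(\tau^{p-1}F_i(x)/r_i+(1-1/p)(1-\tau^p)|x|\bigr)
$$
coincides on $\SS$ with $((F_i/r_i)^p+p-1)/p$. In particular, $g_i\le1$ on $\SS$, and $g_i$ is the support function of an element of $\K$. Theorem~\ref{maintheo}(a), applied with the masses $r_i^p/Q$, yields $\lambda_i\ge0$ with sum $1$, at most $N$ of them nonzero, such that
$$
\Bigl\|\sum_i(\lambda_i-r_i^p/Q)g_i\Bigr\|_\infty\le c\sqrt n\,N^{-\alpha}.
$$
The coefficients on the left have sum zero, so the additive constants cancel. With $w_i=Q\lambda_i/r_i^p$, we obtain
$$
\Bigl\|\sum_iw_iF_i^p-F^p\Bigr\|_\infty\le c\,pQ\sqrt n\,N^{-\alpha}.
$$
Part (a) now follows from (\ref{totalmass}), the inequality $F\ge1$ on $\SS$, and homogeneity.

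For part (b), let $u\in\SS$, and let $G_u$ be the positively homogeneous function given on $\SS$ by
$$
G_u(x)=(1+|\ip ux|/2)^{1/p}.
$$
We claim that $G_u$ is a norm. It is even, positive on $\SS$, and equal to the maximum of the homogeneous extensions of the two smooth functions $\varphi=(1+s)^{1/p}$, $s=\pm\ip ux/2$. Such an extension is convex if $\varphi+\varphi''\ge0$ along every great circle, parametrized by arc length. Along such a circle, $s''=-s$ and $|s|,|s'|\le1/2$. Hence
$$
\frac{\varphi''}\varphi=-\frac1p\,\frac s{1+s}-\frac1p\Bigl(1-\frac1p\Bigr)\frac{(s')^2}{(1+s)^2}\ge-\frac13-\frac14>-1,
$$
which proves the claim.

Let $\eta>0$, and choose $u_1,\dots,u_m\in\SS$ such that $m^{-1}\sum_i|\ip{u_i}x|$ differs from $\gamma_n$ by at most $\eta$ on $\SS$. This is possible by the law of large numbers and equicontinuity. Put $F_i=m^{-1/p}G_{u_i}$, so that $1\le\sum_iF_i^p\le3/2$ on $\SS$. Suppose that (\ref{normineq}) holds with at most $N$ nonzero weights; we may assume that $\e\le1/2$. Let
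$$
W=\frac1m\sum_iw_i,\qquad f(x)=\frac1m\sum_iw_i|\ip{u_i}x| .
$$
On $\SS$, we have $1/2\le\sum_iw_iF_i^p=W+f/2\le3W/2$, so $W\ge1/3$. Also,
$$
\|W+f/2-1-\gamma_n/2\|_\infty\le3\e/2+\eta/2 .
$$
Lemma~\ref{varlemma} now gives $3\e+\eta\ge c\,n^{-5/4}N^{-\alpha}$. We complete the proof by choosing $\eta$ at the outset to be half of the right side.
\qed

\noindent\textsc{Proof of Theorem~\ref{convtheo}.}
The assertion of (a) is invariant under invertible linear maps, so we may assume that $B\subseteq K-a\subseteq nB$ for some $a$. Choose $a_i\in K_i$, and let $L_i=K_i-a_i$, $r_i=\max_{\xi\in L_i}|\xi|$, and $Q=\sum_ir_i$. The body $L_i$ contains a segment of length $r_i$, so $\int h_{L_i}d\sigma\ge r_i\gamma_n/2$. The integral of a support function is unchanged by translations of the body. Hence
$$
Q\le\frac2{\gamma_n}\int_\SS h_{K-a}\,d\sigma\le c\,n^{3/2}.
$$
We apply Theorem~\ref{maintheo}(a) to the bodies $L_i/r_i$ with masses $r_i/Q$, omitting those with $r_i=0$. This gives $w_i\ge0$, at most $N$ of them nonzero, with
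$$
d_H\Bigl(\sum_iw_iL_i,\sum_iL_i\Bigr)\le cQ\sqrt n\,N^{-\alpha}\le\e .
$$
With $b=a+\sum_i(w_i-1)a_i$, this says that $d_H(\sum_iw_iK_i-b,\ K-a)\le\e$. Since $h_{K-a}\ge1$ on $\SS$, the inclusions follow.

In (b), the weights will have sum $1$, so we may assume that $f_i(0)=0$. Consider the affine functions $x\mapsto\ip\xi x+t$ which support $f_i$ at interior points of the unit ball. They satisfy $|\xi|\le1$ and $|t|\le2$, and their supremum equals $f_i$ on the closed unit ball. Let $K_i\subset\RR^{d+1}$ be the closed convex hull of the corresponding points $(\xi,t)/\sqrt5$. Then $K_i\in\K$ with $n=d+1$, and
$$
f_i(x)=\sqrt5\,h_{K_i}((x,1)),\qquad|x|\le1 .
$$
Since $|(x,1)|\le\sqrt2$, the result follows from Theorem~\ref{maintheo}(a).
\qed

\end{document}
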